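\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\tp}{tp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{ques}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Generic differential equations are completely disintegrated]{Generic nonlinear differential equations are strongly minimal and completely disintegrated}
\author{Claude}
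\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an algebraic differential equation of order $h\geq 1$ and degree $d\geq 2$ becomes strongly minimal when independent transcendental constants are added to all of its coefficients. Distinct nonalgebraic solutions of the resulting equation, together with their first $h-1$ derivatives, are algebraically independent. For differentially transcendental coefficients, where strong minimality was known for $d\geq 6$, this proves two conjectures of DeVilbiss and Freitag. The theorem applies equally to equations with generic constant coefficients. The proof degenerates the equation to a product of linear equations.
\end{abstract}

\maketitle

\section{Introduction}

Let $f(x)$ be a differential polynomial of order $h\geq 1$ in characteristic zero, and let $Z(f)$ be its set of zeros in a saturated differentially closed field. We study two properties of this set. The first is \emph{strong minimality}, which asks that each definable subset of $Z(f)$ be finite or cofinite. For absolutely irreducible $f$, it says that a solution generates an extension of transcendence degree $0$ or $h$ over every differential field containing the coefficients. The second property concerns several solutions at once. We call $Z(f)$ \emph{completely disintegrated} if every differential field $K$ containing the coefficients of $f$ satisfies
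\begin{equation}\label{eq:ind}
\trdeg_K K\langle a_1,\dots,a_m\rangle=mh\quad\text{for all $m$ and all distinct } a_1,\dots,a_m\in Z(f)\setminus K^{\alg}.
\end{equation}

Poizat \cite[Question 7]{Poizat} asked whether a general nonlinear equation of a given order is strongly minimal. The results closest to ours are the following.
\begin{enumerate}
\item In order one, absolute irreducibility implies strong minimality. Hrushovski and Itai \cite{HI} obtain completely disintegrated equations of order one from $1$-forms on curves.
\item Nagloo and Pillay \cite{NP} prove the independence of distinct solutions of the Painlev\'e equations $P_{II}$ to $P_V$ with generic parameters.
\item Jaoui \cite{Jplanar} proves that a generic planar vector field of degree at least $3$ over the constants is strongly minimal and geometrically trivial. Geometric triviality means that any dependence among solutions is already present in a pair of them.
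\item DeVilbiss and Freitag \cite{DF} consider the equation of order $h>1$ and degree $d$ whose coefficients are independent differential transcendentals. Using the degree of nonminimality of \cite{FM}, they prove that it is strongly minimal when $d\geq 2(h+2)$. Freitag, Jaoui and Moosa \cite{FJMtwo} improve this to $d\geq 6$.
\item Freitag, Jaoui and Moosa \cite{FJMthree} show that, for an irreducible equation of order $h>1$, it is enough to check \eqref{eq:ind} for $m=3$.
\item Jaoui \cite{Jdensity} extends (3) to generic polynomial vector fields of degree $d\geq 2$ on $\Aff^n$ for $n\geq 2$, and to vector fields of large degree on certain other affine varieties. He asks whether distinct solutions are independent, and whether independent generic members of these families are orthogonal \cite[\S1.5]{Jdensity}.
\end{enumerate}

DeVilbiss and Freitag conjecture that their equations are strongly minimal for every $d\geq 2$, and that any two distinct solutions are independent \cite[Conjectures 1.5 and 1.7]{DF}. Their proof needs differentially transcendental coefficients. The theorems in (3) and (6) are over the constants, but concern other families. A scalar equation $f(x)=0$ gives a vector field of very special shape on a hypersurface, with poles where the separant vanishes.

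\subsection{Our approach and results}
Let $\mathcal M_{h,d}$ be the set of monomials of degree at most $d$ in $x,x',\dots,x^{(h)}$, including $1$. Our main result treats constant and nonconstant coefficients together.

\begin{theorem}\label{thm:main}
Let $h\geq 1$ and $d\geq 2$. Let $k_0$ be any differential field, and let $f_0\in k_0\{x\}$ have order at most $h$ and degree at most $d$; we allow $f_0=0$. Let $c=(c_\mu)_{\mu\in\mathcal M_{h,d}}$ be constants which are algebraically independent over $k_0$, and put
\[
f=f_0+\sum_{\mu\in\mathcal M_{h,d}}c_\mu\,\mu .
\]
Then $Z(f)$ is strongly minimal and completely disintegrated, and at most $d$ of its elements are algebraic over $k_0(c)$.
\end{theorem}

\begin{cor}\label{cor:main}
Let $h\geq 1$, $d\geq 2$ and $f=\sum_{\mu\in\mathcal M_{h,d}}\alpha_\mu\mu$. Then $Z(f)$ is strongly minimal and completely disintegrated in each of the following cases.
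\begin{enumerate}
\item The $\alpha_\mu$ are independent differential transcendentals over $\QQ$. In this case no solution is algebraic over $\QQ\langle\alpha\rangle$.
\item The $\alpha_\mu$ are constants which are algebraically independent over $\QQ$.
\item The $\alpha_\mu$ are polynomials of any prescribed degrees in an element $t$ with $t'=1$, and all of their coefficients together are algebraically independent constants.
\end{enumerate}
\end{cor}

Part (1) proves both conjectures of \cite{DF}, the second for any number of solutions. Part (2) answers Poizat's question for scalar equations with constant coefficients, in every order and every degree $d\geq 2$. In classical terms, distinct nonconstant meromorphic solutions of such an equation on a common domain, together with their first $h-1$ derivatives, are algebraically independent over $\mathbb C$. The bound on $d$ is optimal, since a linear equation is never completely disintegrated and is not strongly minimal when $h>1$. We also show that independent generic equations are orthogonal (Corollary \ref{cor:orth}). So both of Jaoui's questions in (6) have positive answers for scalar equations. We do not answer them for his families of vector fields.

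We deduce Theorem \ref{thm:main} from an explicit criterion for equations
\[
\ell_1(x)\cdots\ell_d(x)=\eps\, g(x),
\]
where the $\ell_i$ are linear with constant coefficients and $\eps$ is a transcendental constant. As $\eps$ tends to $0$, a solution tends to a solution of one of the equations $\ell_i=0$. When this limit crosses a second hyperplane $\ell_l=0$, a logarithm appears in the term of order $\eps$. Differentiating with respect to the logarithm moves this solution and fixes every solution which is not crossing a hyperplane at the same time. Dependent solutions must therefore cross simultaneously. This reduces the problem to two solutions whose limits always lie on a common hyperplane, and we show that two such solutions are equal.

Several of the ingredients are classical. Introducing a small parameter and looking for logarithms is Painlev\'e's $\alpha$-method \cite[Chapter XIV]{Ince}, and Ziglin \cite{Ziglin} used branching of solutions to rule out first integrals. Degenerating a hypersurface to a union of hyperplanes is a standard device in algebraic geometry. Valuations are used to prove strong minimality in \cite{FJMN}, and a nonresonance condition like our (A) below is central to \cite{Jdensity}. The proof of Theorem \ref{thm:main} uses neither the degree of nonminimality nor the Zilber trichotomy.

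\subsection{Organization}
Section \ref{sec:notation} fixes notation and proves two preliminary lemmas. The criterion is established in Section \ref{sec:criterion}. In Section \ref{sec:generic} we apply it, first to an explicit equation and then to generic ones. Section \ref{sec:further} treats orthogonality and other notions of genericity, and ends with a question.

\section{Notation}\label{sec:notation}

We work in a sufficiently saturated differentially closed field $(\UU,\delta)$ of characteristic zero and write $a'=\delta a$. Fields of coefficients are small differential subfields of $\UU$. We use basic facts about forking and differential fields, for which see \cite{Pillay,Marker}. A differential polynomial of order at most $h$ is also regarded as a function on the affine space $\Aff^{h+1}$ with coordinates $x,x',\dots,x^{(h)}$.

The first lemma says that \eqref{eq:ind} need only be checked over one field.

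\begin{lemma}\label{lem:base}
Let $f\in K\{x\}$ have order $h\geq 1$, and suppose that \eqref{eq:ind} holds for $K$. Then $Z(f)$ is completely disintegrated. If moreover all elements of $Z(f)\setminus K^{\alg}$ have the same type over $K^{\alg}$, then $Z(f)$ is strongly minimal. This last hypothesis holds when $f$ is absolutely irreducible.
\end{lemma}

\begin{proof}
Let $K_0$ be the differential field generated by the coefficients of $f$. Every tuple has a conjugate over $K_0$ which is independent from $K$ over $K_0$, so \eqref{eq:ind} holds for $K_0$.

Let $K_1\supseteq K_0$, and let $\mathbf a$ be an $m$-tuple of distinct solutions outside $K_1^{\alg}$. Take a Morley sequence $(\mathbf a_n)_{n<\omega}$ in $\tp(\mathbf a/K_1^{\alg})$. All entries of these tuples are distinct, so the sequence is independent over $K_0$ by \eqref{eq:ind}. Choose a finite tuple $b$ from $K_1$ such that $\tp(\mathbf a/K_1)$ does not fork over $K_0b$. By superstability, some $\mathbf a_n$ is independent from $b$ over $K_0$. Hence $\mathbf a$ is independent from $K_1$ over $K_0$, which gives \eqref{eq:ind} for $K_1$.

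In particular, for $K_1\supseteq K^{\alg}$, every solution outside $K_1^{\alg}$ is independent from $K_1$ over $K^{\alg}$. Under the second hypothesis the infinite set $Z(f)$ therefore contains exactly one nonalgebraic type over each such $K_1$, so it is strongly minimal. Finally, an absolutely irreducible $f$ is the minimal differential polynomial over $K^{\alg}$ of each solution of transcendence degree $h$, and so determines its type.
\end{proof}

The second lemma is a form of the Kolchin--Ostrowski theorem \cite{Kolchin} which allows new constants.

\begin{lemma}\label{lem:KO}
Let $k$ be a differential field and $\lambda_1,\dots,\lambda_N\in k$. Suppose that no nontrivial integer combination of the $\lambda_i$ has the form $b'/b$ with $b\in k^\times$. In any differential field extension of $k$, let $E_1,\dots,E_N$ be nonzero elements with $E_i'=\lambda_iE_i$, and let $C$ be a field of constants. Then the $E_i$ are algebraically independent over $k(C)$.
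\end{lemma}

\begin{proof}
For $\nu\in\mathbb N^N$, say that $u$ has weight $\nu$ if $u'=(\nu\cdot\lambda)u$. Let $V_\nu$ be the $k$-span of the elements of weight $\nu$. Consider a minimal $k$-linear relation $\sum b_pu_p=0$, with $b_1=1$, among nonzero elements $u_p$ of weights $\nu_p$. By minimality, its derivative is $\nu_1\cdot\lambda$ times the relation itself. So $b_p'/b_p=(\nu_1-\nu_p)\cdot\lambda$, and all the weights are equal. Thus the sum of the $V_\nu$ is direct. As $k[C]E^\nu\subseteq V_\nu$, the monomials $E^\nu$ are linearly independent over $k[C]$.
\end{proof}

For an algebraically closed field $\Omega$ of characteristic zero, let $\mathcal P_\Omega=\bigcup_q\Omega((t^{1/q}))$ be the field of Puiseux series. It is algebraically closed, and we give it the derivation $\partial=d/dt$. Let $S_\Omega=\mathcal P_\Omega[\log t]$, where $\log t$ is an indeterminate with $\partial\log t=1/t$. Integration by parts shows that $\partial$ is surjective on $S_\Omega$, and its kernel is $\Omega$. Conjugating by the power series $\exp(\lambda t)$, we obtain for each $\lambda\in\Omega$:
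\begin{equation}\label{eq:S}
\partial-\lambda\text{ is surjective on }S_\Omega,\qquad\text{and}\qquad(\partial-\lambda)\eta\in\Omega[[t]]\ \Longrightarrow\ \eta\in\Omega[[t]].
\end{equation}

\section{A criterion for strong minimality and disintegration}\label{sec:criterion}

Fix $h\geq 1$, $d\geq 2$ and a differential field $k$. Let $\gamma_i$ and $\lambda_{ij}$, for $1\leq i\leq d$ and $1\leq j\leq h$, be constants of $k$. Put
\[
P_i(T)=\prod_{j=1}^h(T-\lambda_{ij}),\qquad \ell_i(x)=P_i(\delta)(x-\gamma_i).
\]
Let $g\in k\{x\}$ have order at most $h$ and degree at most $d$, and let $\eps$ be a constant transcendental over $k$. Throughout this section,
\[
K=k(\eps),\qquad f=\ell_1\cdots\ell_d-\eps g .
\]
We make two assumptions. The first is:
\begin{itemize}
\item[(A)] The $\gamma_i$ are distinct, and no nontrivial integer combination of the $\lambda_{ij}$ has the form $b'/b$ with $b\in k^\times$.
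\end{itemize}
In particular the $\lambda_{ij}$ are distinct and nonzero. The hyperplane $\ell_i=0$ of $\Aff^{h+1}$ passes through $o_i=(\gamma_i,0,\dots,0)$, and its direction is spanned by the vectors $v_{ij}=(1,\lambda_{ij},\dots,\lambda_{ij}^h)$. For $l\neq i$ we have
\begin{equation}\label{eq:restr}
\ell_l\Big(o_i+\sum_jy_jv_{ij}\Big)=P_l(0)(\gamma_i-\gamma_l)+\sum_jP_l(\lambda_{ij})\,y_j ,
\end{equation}
and by (A) all $h+1$ coefficients on the right are nonzero. So the line through $o_i$ with direction $v_{ij}$ meets $\ell_l=0$ in a single point $q_{ijl}$. The second assumption is:
\begin{itemize}
\item[(B)] For all $i$, $j$ and $l\neq i$, neither $g$ nor any $\ell_p$ with $p\neq i,l$ vanishes at $q_{ijl}$.
\end{itemize}
We will show that under (A) and (B), $Z(f)$ is strongly minimal and completely disintegrated.

\begin{lemma}\label{lem:irr}
The polynomial $f$ is absolutely irreducible.
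\end{lemma}

\begin{proof}
Suppose that $f=f_1f_2$ over $K^{\alg}$, with both factors of positive degree. By Puiseux's theorem and Gauss's lemma, we may take the factors to have coefficients in $k^{\alg}[[\pi]]$, where $\pi^e=\eps$ for some $e$. Modulo $\pi$ their product still has degree $d$, so neither degree drops. Hence there are $i\neq l$ such that $\ell_i$ divides the reduction of $f_1$ and $\ell_l$ divides that of $f_2$.

Both factors are then nonunits in the ring of formal power series over $k^{\alg}$ in $\pi$ and the coordinates centred at $q_{i1l}$. In this ring $g$ is a unit by (B), and $f=g\cdot(UV-\pi^e)$ with $U=\ell_i$ and $V=g^{-1}\prod_{p\neq i}\ell_p$. By (B), $V$ is a unit times $\ell_l$. So $\pi,U,V$ are part of a regular system of parameters. But then $UV-\pi^e$ is irreducible, a contradiction.
\end{proof}

\subsection{Limits of solutions}
Fix $a_1,\dots,a_m\in Z(f)$ and let $n=\trdeg_KK\langle a_1,\dots,a_m\rangle$. The coefficient of $(x^{(h)})^d$ in $f$ lies in $1+\eps k$, so $a_s^{(h)}$ is algebraic over $K(a_s,\dots,a_s^{(h-1)})$. Differentiating its minimal polynomial gives $K\langle a_s\rangle=K(a_s,\dots,a_s^{(h)})$.

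Let $Y\subseteq\Aff^1\times(\mathbb P^{h+1})^m$ be the Zariski closure over $k$ of the point
\[
\big(\eps,\ [1:a_1:\dots:a_1^{(h)}],\ \dots,\ [1:a_m:\dots:a_m^{(h)}]\big).
\]
For $e\geq 1$, choose a constant $\pi$ with $\pi^e=\eps$. Put $L=K\langle a_1,\dots,a_m\rangle(\pi)$, and let $W$ be the normalization of $Y$ in $L$. This is a normal $k$-variety of dimension $n+1$, proper and dominant over $\Aff^1$. Its fibre over $\eps=0$ is therefore nonempty and of pure dimension $n$.

\begin{definition}
A \emph{limit} is the local ring $\OO\subseteq L$ of $W$ at the generic point of an irreducible component of the fibre over $\eps=0$.
\end{definition}

There are finitely many limits, and each is a discrete valuation ring. We take $e$ divisible by the multiplicities of all components of the fibre $\eps=0$ in the normalization of $Y$. By Abhyankar's lemma, \emph{$\pi$ is then a uniformizer of every limit}.

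Fix a limit $\OO$. We write $u\mapsto\bar u$ for its residue map and $\bar L$ for its residue field, which has transcendence degree $n$ over $k$. For each $s$, let $\nu_s\geq 0$ be least such that $z_s=\pi^{\nu_s}a_s$ and its first $h$ derivatives lie in $\OO$. Let $\theta_s\in\{0,1\}$ be the residue of $\pi^{\nu_s}$. Since $W$ is finite over $Y$, the field $\bar L$ is algebraic over the field generated over $k$ by the projective points
\begin{equation}\label{eq:point}
\big[\theta_s:\overline{z_s}:\overline{z_s'}:\dots:\overline{z_s^{(h)}}\big],\qquad 1\leq s\leq m.
\end{equation}

Multiplying $f(a_s)=0$ by $\pi^{d\nu_s}$ shows that $\pi^{\nu_s}\ell_i(a_s)\in\pi\OO$ for some $i=i_s$. We call $i_s$ the \emph{index} of $a_s$; it is unique by the next lemma. Consider the Lagrange polynomials
\[
Q_{ij}(T)=\prod_{r\neq j}\frac{T-\lambda_{ir}}{\lambda_{ij}-\lambda_{ir}}.
\]
They satisfy $\sum_jQ_{ij}=1$ and $(T-\lambda_{ij})Q_{ij}=\kappa_{ij}P_i$ for nonzero constants $\kappa_{ij}\in k$. With $i=i_s$, put $y_{sj}=Q_{ij}(\delta)(z_s-\pi^{\nu_s}\gamma_i)\in\OO$. Then
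\begin{equation}\label{eq:y}
z_s=\pi^{\nu_s}\gamma_i+\sum_jy_{sj},\qquad y_{sj}'-\lambda_{ij}y_{sj}=\kappa_{ij}\,\pi^{\nu_s}\ell_i(a_s).
\end{equation}

\begin{lemma}\label{lem:limit}
Let $\OO$ be a limit, let $1\leq s\leq m$, and let $i=i_s$.
\begin{enumerate}
\item If the residues of $u_1,\dots,u_n\in\OO$ form a transcendence basis of $\bar L/k$, then $\OO$ is formally \'etale over the polynomial ring $k[\pi,u_1,\dots,u_n]$.
\item We have $\delta\OO\subseteq\OO$, so $\bar L$ is a differential field extension of $k$. It is algebraic over the field generated over $k$ by all the $\bar y_{rj}$, and $\bar y_{sj}'=\lambda_{ij}\bar y_{sj}$.
\item The elements $\theta_s,\bar y_{s1},\dots,\bar y_{sh}$ are not all zero. For $p\neq i$, the residue of $\pi^{\nu_s}\ell_p(a_s)$ is
\[
P_p(0)(\gamma_i-\gamma_p)\theta_s+\sum_jP_p(\lambda_{ij})\bar y_{sj}\neq 0.
\]
Consequently
\begin{equation}\label{eq:R}
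\pi^{\nu_s}\ell_i(a_s)=\eps R_s,\qquad\text{where}\quad R_s=\frac{\pi^{d\nu_s}g(a_s)}{\prod_{p\neq i}\big(\pi^{\nu_s}\ell_p(a_s)\big)}\in\OO .
\end{equation}
\item Suppose that $\nu_r=\nu_s=0$, that $i_r=i$, and that $a_r-a_s=\pi^Nu$ with $N\geq 0$ and $u\in\OO$. Then $P_i(\delta)\bar u=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The ring $\OO$ dominates the discrete valuation ring $k[\pi,u]_{(\pi)}$. The extension of fraction fields is finite, $\pi$ is a uniformizer of both rings, and the residue characteristic is zero. So $\OO$ is a localization of an \'etale $k[\pi,u]$-algebra.

(2) For each $r$ we have $\pi^{\nu_r}\ell_{i_r}(a_r)\in\pi\OO$. So the residue of $z_r^{(h)}$ is a $k$-linear combination of $1$ and the residues of the lower derivatives. We can therefore choose the $u_1,\dots,u_n$ of (1) among the $z_r^{(j)}$ with $j<h$. Then $\delta$ maps $k[\pi,u]$ into $\OO$. By (1) this map extends to a derivation $\OO\to\OO$. The extension agrees with $\delta$, because $L$ is algebraic over $k(\pi,u)$. As $\pi'=0$, the derivation descends to $\bar L$. The other assertions follow from \eqref{eq:y}.

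(3) If $\theta_s$ and all $\bar y_{sj}$ were zero, then $\bar z_s$ and its derivatives would be zero, contradicting the minimality of $\nu_s$. The formula for the residue follows from \eqref{eq:y} and (2). Its coefficients are nonzero constants, and its terms lie in the eigenspaces of $\delta$ for the distinct eigenvalues $0,\lambda_{i1},\dots,\lambda_{ih}$. So it is nonzero. Equation \eqref{eq:R} now restates $f(a_s)=0$.

(4) By (2), $a_r^{(j)}\equiv a_s^{(j)}$ modulo $\pi^N\OO$ for all $j$. The denominators of $R_r$ and $R_s$ are units, so $R_r-R_s\in\pi^N\OO$. Hence
\[
P_i(\delta)u=\pi^{-N}\big(\ell_i(a_r)-\ell_i(a_s)\big)=\eps\pi^{-N}(R_r-R_s)\in\pi\OO.\qedhere
\]
\end{proof}

\begin{definition}
At a given limit, $a_s$ is \emph{finite} if $\nu_s=0$. It is \emph{moving} if it is finite and $k\langle\bar a_s\rangle\neq k$. Two solutions $a_r,a_s$ are \emph{linked} if they are finite, have the same index, and satisfy $k\langle\bar a_r\rangle=k\langle\bar a_s\rangle$.
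\end{definition}

If $a_s$ is finite, then $k\langle\bar a_s\rangle=k(\bar y_{s1},\dots,\bar y_{sh})$. By Lemma \ref{lem:KO}, it is then moving exactly when some $\bar y_{sj}$ is nonzero.

\subsection{Crossing a second hyperplane}\label{ss:cross}
Suppose that $a_s$ is moving at the limit $\OO$, with index $i$, and fix $l\neq i$. We will expand the elements of $\bar L$ around a time at which $\ell_l(\bar a_s)$ vanishes.

In some differential field extension of $\bar L$, choose nonzero elements $E_{pj}$ with $E_{pj}'=\lambda_{pj}E_{pj}$, for all $p\leq d$ and $j\leq h$. Let $\hat L=\bar L(E)$, let $C$ be the field of constants of $\hat L$, and let $M=k(C)$. We have $\bar y_{rj}=A_{rj}E_{i_rj}$ with $A_{rj}\in C$. So $\hat L$ is algebraic over $M(E)$. By Lemma \ref{lem:KO}, the $E_{pj}$ are algebraically independent over $M$.

Let $X=(X_{pj})$ be indeterminates. For $p\neq i_r$, the residue of $\pi^{\nu_r}\ell_p(a_r)$ is $\Lambda_{rp}(E)$, where
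\[
\Lambda_{rp}(X)=P_p(0)(\gamma_{i_r}-\gamma_p)\theta_r+\sum_jP_p(\lambda_{i_rj})A_{rj}X_{i_rj}\ \neq 0 .
\]
Since $a_s$ is moving, $\Lambda=\Lambda_{sl}$ has nonzero constant term and nonzero linear part. Let $\xi=(\xi_{pj})$ be a generic point over $M$ of the hyperplane $\Lambda=0$, with coordinates in an algebraically closed field $\Omega\supseteq M$. A polynomial in $M[X]$ vanishes at $\xi$ exactly when it is divisible by $\Lambda$. As $\Lambda$ is not homogeneous,
\begin{equation}\label{eq:hom}
\text{no nonzero homogeneous polynomial in $M[X]$ vanishes at $\xi$.}
\end{equation}
In particular every $\xi_{pj}$ is nonzero.

The Taylor map $u\mapsto\sum_Nu^{(N)}t^N/N!$ embeds $(M,\delta)$ in $(\Omega[[t]],\partial)$ and is the identity on $C$. By Lemma \ref{lem:KO}, the series $\xi_{pj}\exp(\lambda_{pj}t)$ are algebraically independent over its image. So the Taylor map extends to a differential embedding of $M(E)$ which sends $E_{pj}$ to $\xi_{pj}\exp(\lambda_{pj}t)$. We extend it further to a field embedding
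\[
\sigma\colon\hat L\longrightarrow\mathcal P_\Omega .
\]
This embedding is differential, because $\hat L$ is algebraic over $M(E)$. For $G\in M[X]$, the series $\sigma(G(E))$ lies in $\Omega[[t]]$ and has constant term $G(\xi)$. In particular $\sigma(\bar z_r)\in\Omega[[t]]$ for every $r$.

\begin{lemma}\label{lem:cross}
The embedding $\sigma$ has the following properties.
\begin{enumerate}
\item The series $\sigma(\ell_l(\bar a_s))$ has a simple zero at $t=0$. The series $\sigma(g(\bar a_s))$, and the series $\sigma(\ell_p(\bar a_s))$ for $p\neq i,l$, are units of $\Omega[[t]]$.
\item If $a_r$ is not linked to $a_s$, then $\sigma(\Lambda_{rp}(E))$ is a unit of $\Omega[[t]]$ for every $p\neq i_r$.
\item The series $\exp(\lambda_{i1}t),\dots,\exp(\lambda_{ih}t)$ are linearly independent over $\sigma(\hat L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\ell_l(\bar a_s)=\Lambda(E)$ and $\Lambda(\xi)=0$. The derivative of $\Lambda(E)$ is a nonzero homogeneous linear form in $E$, so the zero is simple by \eqref{eq:hom}.

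Let $H$ be $g$ or one of the $\ell_p$ with $p\neq i,l$. Then $H(\bar a_s)=G(E)$, where $G(X)=H(o_i+\sum_jA_{sj}X_{ij}v_{ij})$. Choose $j$ with $A_{sj}\neq 0$. For a suitable value of $X$, the argument of $H$ is $q_{ijl}$. At this value $\Lambda$ vanishes by \eqref{eq:restr}, while $G$ does not, by (B). So $\Lambda$ does not divide $G$, and $G(\xi)\neq 0$.

(2) If $\Lambda_{rp}(\xi)=0$, then $\Lambda_{rp}=b\Lambda$ with $b\in M^\times$. Comparing constant terms gives $\theta_r=1$ and $b\in k^\times$. Comparing linear parts gives $i_r=i$ and $A_{rj}\in k^\times A_{sj}$ for all $j$. Hence $a_r$ is linked to $a_s$.

(3) We have $\exp(\lambda_{ij}t)=\sigma(E_{ij})/\xi_{ij}$. A linear dependence would make the constants $1/\xi_{i1},\dots,1/\xi_{ih}$ of $\mathcal P_\Omega$ linearly dependent over the differential subfield $\sigma(\hat L)$. They would then be linearly dependent over its field of constants $C$. Clearing denominators contradicts \eqref{eq:hom}.
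\end{proof}

Next we lift this expansion to all orders in $\pi$, at the price of allowing logarithms. Write $S=S_\Omega$, and let $\partial$ act on $S[[\pi]]$ coefficientwise.

\begin{lemma}\label{lem:lift}
There is a differential ring homomorphism $\varphi\colon\OO\to S[[\pi]]$ such that
\begin{equation}\label{eq:lift}
\varphi(\pi)=\pi,\qquad\varphi|_k=\sigma|_k,\qquad\varphi(w)\equiv\sigma(\bar w)\pmod\pi\quad\text{for all }w\in\OO .
\end{equation}
\end{lemma}

\begin{proof}
Choose $u_1,\dots,u_n$ among the $y_{rj}$ so that their residues form a transcendence basis of $\bar L/k$. By \eqref{eq:y}, we have $u_b'=\mu_bu_b+\pi w_b$ for $1\leq b\leq n$, where $w_b\in\OO$ and $\mu_b$ is one of the $\lambda_{pj}$.

Consider the tuples $\eta\in S[[\pi]]^n$ with $\eta_b\equiv\sigma(\bar u_b)$ modulo $\pi$. By Lemma \ref{lem:limit}(1), for each such $\eta$ there is a unique ring homomorphism $\varphi_\eta$ which satisfies \eqref{eq:lift} and sends each $u_b$ to $\eta_b$. Uniqueness also holds modulo each $\pi^N$. Thus $\varphi_\eta$ modulo $\pi^N$ depends only on $\eta$ modulo $\pi^N$.

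By \eqref{eq:S}, the operator $\partial-\mu_b$ has an $\Omega$-linear right inverse $I_b$ on $S$. We apply it coefficientwise on $S[[\pi]]$. The map
\[
\eta\longmapsto\big(\sigma(\bar u_b)+\pi I_b(\varphi_\eta(w_b))\big)_{1\leq b\leq n}
\]
is a $\pi$-adic contraction, so it has a fixed point $\eta$. Put $\varphi=\varphi_\eta$. Then
\[
\partial\varphi(u_b)=\mu_b\eta_b+\pi\varphi(w_b)=\varphi(u_b').
\]
Thus $\partial\varphi-\varphi\delta$ is a derivation from $\OO$ to the $\OO$-module $S[[\pi]]$ which vanishes on $k[\pi,u]$. By Lemma \ref{lem:limit}(1), it is zero.
\end{proof}

\begin{prop}\label{prop:key}
Suppose that, at some limit, $a_s$ is moving and is not linked to any $a_r$ with $r\neq s$. Let $F=K\langle a_r:r\neq s\rangle$. Then $\trdeg_FF\langle a_s\rangle=h$.
\end{prop}

\begin{proof}
We keep the notation above and extend $\varphi$ to $L=\OO[1/\pi]$. Let
\[
D=\frac{\partial}{\partial\log t}\circ\varphi\colon L\longrightarrow S[[\pi]][1/\pi].
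\]
This is a derivation, where $L$ acts on the target through $\varphi$. It vanishes on $k(\pi)$.

We first show that $D$ vanishes on $F$. Let $r\neq s$ and write $\varphi(z_r)=\sum_N\zeta_N\pi^N$. It suffices to prove that every $\zeta_N$ lies in $\Omega[[t]]$. This is true of $\zeta_0=\sigma(\bar z_r)$. Suppose that it is true of $\zeta_0,\dots,\zeta_{N-1}$. By \eqref{eq:R},
\[
P_{i_r}(\partial)\big(\varphi(z_r)-\pi^{\nu_r}\gamma_{i_r}\big)=\pi^e\varphi(R_r).
\]
The numerator and denominator of $R_r$ are polynomials over $k$ in $\pi,z_r,\dots,z_r^{(h)}$. By Lemma \ref{lem:cross}(2), the image of the denominator is congruent modulo $\pi$ to a unit of $\Omega[[t]]$. So the coefficients of $\pi^0,\dots,\pi^{N-1}$ in $\varphi(R_r)$ lie in $\Omega[[t]]$. Since $e\geq 1$, comparing coefficients of $\pi^N$ gives $P_{i_r}(\partial)\zeta_N\in\Omega[[t]]$. By \eqref{eq:S}, $\zeta_N\in\Omega[[t]]$.

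Now we compute $D(y_{sj})$. By \eqref{eq:y} and \eqref{eq:R},
\[
(\partial-\lambda_{ij})\varphi(y_{sj})=\kappa_{ij}\pi^e\varphi(R_s).
\]
By Lemma \ref{lem:cross}(1), $\sigma(\bar R_s)\in\rho/t+\Omega[[t]]$ for some $\rho\in\Omega^\times$. So the coefficients of $\pi^0,\dots,\pi^{e-1}$ in $\varphi(y_{sj})$ lie in $\Omega[[t]]$, and the coefficient of $\pi^e$ lies in
\[
\kappa_{ij}\rho\exp(\lambda_{ij}t)\log t+\Omega[[t]].
\]
Therefore
\begin{equation}\label{eq:D}
D(y_{sj})\equiv\pi^e\kappa_{ij}\,\rho\exp(\lambda_{ij}t)\pmod{\pi^{e+1}}.
\end{equation}

Suppose that $\trdeg_FF\langle a_s\rangle<h$. Then $y_{s1},\dots,y_{sh}$ satisfy a nonzero polynomial over $F$, which we take of least degree. Applying $D$ gives $\sum_j\varphi(b_j)D(y_{sj})=0$, where the $b_j\in L$ are the values of the partial derivatives and are not all zero. After scaling by a power of $\pi$, the $b_j$ lie in $\OO$ and one of them is a unit. Now \eqref{eq:D} gives
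\[
\sum_j\sigma(\bar b_j)\,\kappa_{ij}\exp(\lambda_{ij}t)=0,
\]
contradicting Lemma \ref{lem:cross}(3).
\end{proof}

\subsection{Pairs of solutions, and the criterion}
Proposition \ref{prop:key} says nothing about two solutions which are always linked. To treat them, we compare two components of the special fibre at a point where they meet.

\begin{prop}\label{prop:pair}
Let $m=2$, and let $\Sigma$ be the set of limits at which $a_1$ and $a_2$ are both finite. Suppose that $\Sigma$ is nonempty, and that at each limit in $\Sigma$ the two solutions are moving and have the same index. Then $a_1=a_2$.
\end{prop}

\begin{proof}
Let $B$ be the integral closure in $L$ of
\[
B_0=k\big[\eps,a_1,\dots,a_1^{(h)},a_2,\dots,a_2^{(h)}\big].
\]
It is the coordinate ring of the part of $W$ lying over the standard affine chart. So $B$ is a normal noetherian domain, and $\Sigma$ consists of its localizations at the height one primes containing $\pi$.

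Suppose that $a_1\neq a_2$. Let $N\geq 0$ be the least valuation of $a_2-a_1$ at a limit in $\Sigma$, and put $u=\pi^{-N}(a_2-a_1)$. The elements $u,\dots,u^{(h)}$ lie in $B[1/\pi]$ and in every member of $\Sigma$. By normality they lie in $B$.

Choose $\OO\in\Sigma$ in which $u$ is a unit, and let $i$ be the common index there. Fix $l\neq i$ and carry out the construction of \S\ref{ss:cross} with $s=1$. The map $b\mapsto\sigma(\bar b)$ sends $B_0$ into $\Omega[[t]]$. By integrality, it sends $B$ to Puiseux series with no negative powers of $t$. Taking the constant term gives a ring homomorphism $\chi\colon B\to\Omega$. By Lemma \ref{lem:cross}(1), the prime ideal $\mathfrak q=\ker\chi$ contains $\ell_l(a_1)$ but not $g(a_1)$.

The element $\ell_l(a_1)$ is nonzero, being a unit of $\OO$. By Krull's principal ideal theorem it lies in a height one prime $\mathfrak p\subseteq\mathfrak q$. Since $\eps g(a_1)=\prod_p\ell_p(a_1)\in\mathfrak p$ and $g(a_1)\notin\mathfrak p$, we have $\pi\in\mathfrak p$. So $B_{\mathfrak p}\in\Sigma$. At this limit $a_1$ has index $l$, and hence so does $a_2$. Lemma \ref{lem:limit}(4), applied to $B_{\mathfrak p}$, shows that $P_l(\delta)u\in\mathfrak p$. Therefore $\chi(P_l(\delta)u)=0$.

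On the other hand, Lemma \ref{lem:limit}(4) applied to $\OO$ gives $P_i(\delta)\bar u=0$. So $\bar u=\sum_j\beta_jE_{ij}$, with $\beta_j\in C$ not all zero. Hence
\[
\chi(P_l(\delta)u)=\sum_jP_l(\lambda_{ij})\,\beta_j\,\xi_{ij},
\]
which is nonzero by \eqref{eq:hom}. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:criterion}
Assume \textup{(A)} and \textup{(B)}, and let $f=\ell_1\cdots\ell_d-\eps g$. Then $Z(f)$ is strongly minimal and completely disintegrated, and at most $d$ of its elements are algebraic over $K=k(\eps)$.
\end{theorem}

\begin{proof}
By Lemmas \ref{lem:base} and \ref{lem:irr}, the first two assertions follow from \eqref{eq:ind} for $K$. Suppose that $a_1,\dots,a_m$ is a counterexample with $m$ minimal. Then $1\leq n<mh$. By minimality, each $a_s$ generates an extension of transcendence degree less than $h$ over $K\langle a_r:r\neq s\rangle$. Proposition \ref{prop:key} therefore gives:
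\begin{equation}\label{eq:linked}
\text{at every limit, each moving $a_s$ is linked to some $a_r$ with $r\neq s$.}
\end{equation}

\emph{The case $m=1$.} Take any limit. The coordinates of the point \eqref{eq:point} are $k$-linear combinations of $\theta_1,\bar y_{11},\dots,\bar y_{1h}$. So $\bar L$ is algebraic over the field generated over $k$ by the ratios of the nonzero elements of this list. If $\theta_1=0$, then the nonzero $\bar y_{1j}$ are algebraic over the field generated by their own ratios. This is impossible, as they are algebraically independent over $k$ by Lemma \ref{lem:KO}. So $a_1$ is finite. It is moving because $n\geq 1$, and this contradicts \eqref{eq:linked}.

\emph{The case $m\geq 2$.} Let $\mathbf b$ list the $a_s^{(j)}$ with $s<m$ and $j<h$. By minimality of $m$, this tuple is algebraically independent over $K$. Extend the $\eps$-adic valuation of $k(\mathbf b)(\eps)$ to $L$. By properness, the extended valuation has a centre $w$ on $W$, lying over $\eps=0$. The equation $f=0$ shows that $a_s^{(h)}$ lies in the valuation ring for $s<m$. So the $a_s^{(j)}$ with $s<m$ and $j\leq h$ are regular at $w$, and every nonzero element of $k[\mathbf b]$ is a unit at $w$. The same is then true in the limit $\OO$ attached to any component through $w$.

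At $\OO$, the solutions $a_1,\dots,a_{m-1}$ are thus finite, and the residues of $\mathbf b$ are algebraically independent over $k$. So these solutions are moving and no two of them are linked. By \eqref{eq:linked}, each is linked to $a_m$. Being linked is transitive, so $m=2$. Moreover $a_1$ and $a_2$ are both finite at $\OO$.

Now take any limit at which both are finite. One of them is moving, because $n\geq 1$. By \eqref{eq:linked} they are linked, so both are moving and they have the same index. Proposition \ref{prop:pair} gives $a_1=a_2$, a contradiction.

\emph{Algebraic solutions.} Let $a_1,\dots,a_m$ be distinct solutions in $K^{\alg}$, and take any limit. Then $\bar L$ is algebraic over $k$. By Lemma \ref{lem:KO}, each operator $\delta-\lambda_{ij}$ is injective on $\bar L$, and hence so is each $P_i(\delta)$. Thus all $\bar y_{sj}$ vanish, and every $a_s$ is finite by Lemma \ref{lem:limit}(3). If two of the $a_s$ had the same index, we could write their difference as $\pi^Nu$ with $u$ a unit, contradicting Lemma \ref{lem:limit}(4). So $m\leq d$.
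\end{proof}

\section{Strong minimality and disintegration of generic equations}\label{sec:generic}

\subsection{An explicit example}
When $d=2$ and $g=1$, condition (B) is automatic. This gives quadratic examples of every order with a single transcendental parameter.

\begin{theorem}
Let $h\geq 1$, let $p_1,\dots,p_{2h}$ be distinct primes, and let $\eps$ be a transcendental complex number. Then the solution set of
\[
\Big(\prod_{j=1}^{h}(\delta-\sqrt{p_j})\,x\Big)\cdot\Big(\prod_{j=h+1}^{2h}(\delta-\sqrt{p_j})\,(x-1)\Big)=\eps
\]
is strongly minimal and completely disintegrated.
\end{theorem}

\begin{proof}
Take $k=\QQ^{\alg}$, $\gamma_1=0$, $\gamma_2=1$ and $g=1$. The only logarithmic derivative in $k$ is $0$, and the $\sqrt{p_j}$ are linearly independent over $\QQ$. So (A) holds and Theorem \ref{thm:criterion} applies.
\end{proof}

\subsection{Generic equations of every order and degree}
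The equations of Section \ref{sec:criterion} look special, but every generic equation is conjugate to one of them.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose constants $\lambda_{ij}$, $\gamma_i$ and $\eps$ which are algebraically independent over $k_0(c)$. Put $k=k_0(c,\lambda,\gamma)$, and take for $g$ the polynomial $f$ of Theorem \ref{thm:main}.

We check (A). The derivation does not raise total degree in the polynomial ring $k_0(c)[\lambda,\gamma]$. So for $b\in k^\times$, the rational function $b'/b$ has degree at most $0$ in $(\lambda,\gamma)$. A nontrivial integer combination of the $\lambda_{ij}$ has degree $1$.

We check (B). The point $q_{ijl}$ has coordinates in $\QQ(\lambda,\gamma_i,\gamma_l)$. For $p\neq i,l$, the value $\ell_p(q_{ijl})$ is the sum of $-P_p(0)\gamma_p$ and an element of this field, so it is nonzero. The value $g(q_{ijl})$ is a polynomial in $c$ over $k_0(\lambda,\gamma)$, in which the variable attached to the monomial $1$ has coefficient $1$. So it too is nonzero.

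Theorem \ref{thm:criterion} now applies to $\ell_1\cdots\ell_d-\eps f$, which has the same zeros as
\[
f^*=f-\eps^{-1}\ell_1\cdots\ell_d=f_0+\sum_\mu c^*_\mu\,\mu .
\]
Here $c^*_\mu-c_\mu\in\QQ(\lambda,\gamma,\eps)$. Since $k_0(c^*)\subseteq k(\eps)$, all the conclusions of Theorem \ref{thm:main} hold for $f^*$ and $c^*$.

The tuple $c$ is algebraically independent over $k_0(\lambda,\gamma,\eps)$, and hence so is the tuple of constants $c^*$. Thus $\tp(c^*/k_0)=\tp(c/k_0)$. An automorphism of $\UU$ over $k_0$ takes $c^*$ to $c$ and $f^*$ to $f$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For (2), take $k_0=\QQ$ and $f_0=0$. For (3), let $c$ consist of the constant terms of the $\alpha_\mu$, and let $k_0$ be generated by $t$ and the remaining coefficients.

For (1), choose constants $c$ which are algebraically independent over $\QQ\langle\alpha\rangle$. Theorem \ref{thm:main} applies to the equation with coefficients $\alpha+c$. These are again independent differential transcendentals, so they have the same type as $\alpha$.

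It remains to exclude algebraic solutions in (1). Let $\alpha_1$ be the constant term of $f$, and let $k_1$ be the differential field generated by the other coefficients. For any solution $a$, the equation expresses $\alpha_1$ as a fixed differential polynomial in $a$ over $k_1$. So $a$ is differentially transcendental over $k_1$, and this determines $\tp(a,\alpha_1/k_1)$. All solutions therefore have the same type over $\QQ\langle\alpha\rangle$. There are infinitely many of them, so none is algebraic.
\end{proof}

\section{Orthogonality and other notions of genericity}\label{sec:further}

Because the field $k_0$ in Theorem \ref{thm:main} is arbitrary, the bound on algebraic solutions also controls relations with other equations.

\begin{cor}\label{cor:orth}
In the setting of Theorem \ref{thm:main}, the generic type of $Z(f)$ is orthogonal to every type over $k_0^{\alg}$. In particular, two equations as in that theorem, of any orders and degrees, are orthogonal if their tuples of constants $c$ and $\tilde c$ are jointly algebraically independent over $k_0$.
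\end{cor}

\begin{proof}
Let $b$ be a tuple independent from $c$ over $k_0$. We claim that a solution $a\notin k_0(c)^{\alg}$ is not algebraic over $k_0\langle b\rangle(c)$. Otherwise, take a Morley sequence $(a_r,b_r)_{0\leq r\leq d}$ in $\tp(a,b/k_0(c)^{\alg})$. Then $c$ is algebraically independent over $k_1=k_0\langle b_0,\dots,b_d\rangle$, and the $a_r$ are $d+1$ distinct solutions algebraic over $k_1(c)$. This contradicts Theorem \ref{thm:main} over $k_1$.

By the claim and complete disintegration, every Morley sequence in the generic type of $Z(f)$ is independent from $b$ over $k_0(c)$. Let $q$ be a type over $k_0^{\alg}$, and take for $b$ any finite Morley sequence in its nonforking extension to $k_0(c)^{\alg}$. We see that all Morley powers of the two types are weakly orthogonal, so the types are orthogonal. For the last assertion, replace $k_0$ by $k_0(\tilde c)$.
\end{proof}

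The degeneration argument is needed mainly because our generic parameters are constants. When $h>1$, Corollary \ref{cor:main}(1) has a second and much shorter proof, which needs only three differentially transcendental coefficients. It rests on the following theorem.

\begin{fact}[{\cite[Theorem A(a)]{FJMthree}}]\label{fact:three}
Let $f\in K\{x\}$ be irreducible of order $h>1$. If \eqref{eq:ind} holds over $K$ for $m=3$, then it holds over $K$ for all $m$.
\end{fact}

\begin{prop}\label{prop:sparse}
Let $g\in k\{x\}$ have order $h>1$, and let $\alpha_0,\alpha_1,\alpha_2$ be independent differential transcendentals over $k$. Then the zero set of $f=g+\alpha_0+\alpha_1x+\alpha_2x^2$ is strongly minimal and completely disintegrated.
\end{prop}

\begin{proof}
Put $K=k\langle\alpha\rangle$. Since $f$ is monic and linear in $\alpha_0$, it is irreducible over $K$ by Gauss's lemma. Let $\mathbf a=(a_1,a_2,a_3)$ be distinct solutions. Inverting a Vandermonde matrix expresses $\alpha$ as a fixed differential rational function of $\mathbf a$ over $k$. So the $a_s$ are independent differential transcendentals over $k$, and this determines $\tp(\mathbf a,\alpha/k)$.

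Hence all triples of distinct solutions have the same type over $K$. One such triple is a Morley sequence in the type over $K^{\alg}$ of a solution of transcendence degree $h$. So \eqref{eq:ind} holds for $m=3$, and all solutions have the same type over $K^{\alg}$. Now apply Fact \ref{fact:three} and Lemma \ref{lem:base}.
\end{proof}

For instance, the equation $x''+\sum_{i=1}^n\alpha_ix^i=\alpha$ with independent differentially transcendental coefficients is shown to be strongly minimal for $n\geq 8$ in \cite[Theorem 4.1]{DF}. Proposition \ref{prop:sparse} gives this for all $n\geq 2$.

In all three cases of Corollary \ref{cor:main}, the coefficients are algebraically independent over $\QQ$. That condition alone is not enough.

\begin{example}
Let $u=x'-\alpha x-\beta$, and let $A,B$ be polynomials of degree one in $x,x',x''$. Suppose that $\alpha$, $\beta$ and the eight coefficients of $A$ and $B$ are independent differential transcendentals. The line $u=u'=0$ in $\Aff^3$ is given by
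\[
x'=\alpha x+\beta,\qquad x''=(\alpha^2+\alpha')x+\alpha\beta+\beta',
\]
so it is a generic line over $\QQ$. The polynomial $f=Au+Bu'$ is generic among the quadratic polynomials vanishing on it. Every projective quadric surface contains a line, so the ten coefficients of $f$ are algebraically independent over $\QQ$. But $f$ has order two and $Z(f)$ contains the infinite set $Z(u)$ of order one. So $Z(f)$ is not strongly minimal.
\end{example}

Our method needs a transcendental parameter, and it uses the presence of $(x^{(h)})^d$ in the equation. This leaves two natural cases untouched.

\begin{ques}
For $h,d\geq 2$, are the strongly minimal, completely disintegrated equations with coefficients in $\QQ$ Zariski dense among equations of order $h$ and degree $d$? Do both properties hold for $x^{(h)}=G(x,\dots,x^{(h-1)})$, where $G$ is a polynomial of degree $d$ with generic constant coefficients?
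\end{ques}

\end{document}
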